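\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}
\usepackage[capitalize]{cleveref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{result}{Result}

\newcommand{\eps}{\epsilon}
\newcommand{\tO}{\widetilde O}
\newcommand{\ha}{\hat a}
\newcommand{\cW}{\mathcal W}
\newcommand{\Balance}{\textsc{Delayed-Balancing}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\load}{load}
\DeclareMathOperator{\core}{core}
\DeclareMathOperator{\dist}{dist}

\title{Balancing with Delays in Sublinear MPC:\\
Orientation, Densest Subgraph, and Coreness in $O(\log\log n)$ Rounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
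We study edge orientation, densest subgraph, $k$-core decomposition, and
density-dependent coloring in the sublinear MPC model. Every known constant-factor
approximation for these problems takes $\log^{\Omega(1)}n$ rounds. Mitrovi\'c, Pan,
and Sheu (2026) gave a tradeoff between rounds and approximation, and asked whether a
constant factor is possible in $\poly(\log\log n)$ rounds for any of the four.

We show that it is possible for all of them. For any constants $\eps,\delta\in(0,1)$,
we obtain the following with $O(n^\delta)$ local memory and $\tO(m+n^{1+\delta})$
global memory. Here $\alpha$ is the smallest maximum out-degree of an orientation.
\begin{itemize}
\item \textbf{Edge orientation.} Out-degree at most $\lceil(1+\eps)\alpha\rceil$ in
$O(\log\log n)$ rounds.
\item \textbf{Densest subgraph.} A $(1+\eps)$-approximation in $O(\log\log n)$ rounds.
\item \textbf{$k$-core decomposition.} A $(2+\eps)$-approximation of every coreness in
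$O(\log\log n)$ rounds. Under the 1-vs-2-cycles conjecture, this round complexity is
optimal for every constant factor.
\item \textbf{Density-dependent coloring.} At most $(2+\eps)\alpha+1$ colors in
$\poly(\log\log n)$ rounds.
\end{itemize}
With $\tO(m+n)$ global memory, $\poly(\log\log n)$ rounds suffice for a
$(1+\eps)$-approximate densest subgraph and a $(2+\eps)$-approximate orientation.
\end{abstract}

\tableofcontents

\section{Introduction}
In the Massively Parallel Computation (MPC) model~\cite{KSV10,GSZ11}, the input is
spread over machines that hold $S$ words each and communicate in synchronous rounds.
In one round, a machine may send and receive at most $S$ words. The combined memory
of all machines is called the global memory. For graphs with $n$ vertices and $m$
edges, the hardest setting is the sublinear regime, where $S=O(n^\delta)$ for a
constant $\delta\in(0,1)$.

Many graph problems have $O(\log n)$-step algorithms in which vertices talk only to
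their neighbors. Graph exponentiation~\cite{LW10} would compress such an algorithm
into $O(\log\log n)$ MPC rounds if neighborhoods of logarithmic radius fit on a
machine. In general they do not. The sparsification method of Ghaffari and
Uitto~\cite{GU19} recovers part of the speed-up, and Ghaffari, Lattanzi, and
Mitrovi\'c~\cite{GLM19} used it to approximate orientation, densest subgraph, and
coreness in $\sqrt{\log n}\cdot\poly(\log\log n)$ rounds.

Faster algorithms have so far given up accuracy. Ghaffari and Grunau~\cite{GG25}
obtained $O(\log\log n)$-approximate orientations and colorings in
$\poly(\log\log n)$ rounds. Mitrovi\'c, Pan, and Sheu~\cite{MPS26} obtained a factor
$(2+\eps)(i+1)$ in $\log^{1/(i+2)}n\cdot\poly(\log\log n)$ rounds for all four of our
problems, with $i\le2$ for densest subgraph. In $\poly(\log\log n)$ rounds, their
factor is $O(\log\log n/\log\log\log n)$. Both papers leave the following question open.
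\begin{center}
\emph{Is a constant approximation possible in $\poly(\log\log n)$ rounds?}
\end{center}
We answer it affirmatively, and show that the speed-up costs nothing in accuracy.

\subsection{Our results}
Our algorithms are randomized and succeed with high probability. \Cref{tab:summary}
compares them with earlier work.

\begin{table}[ht]
\centering\small
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|l|l|l|l|}
\hline
Reference & Approximation & Rounds & Global memory\\\hline
\multicolumn{4}{|l|}{\textbf{Edge orientation}}\\\hline
\cite{GLM19} & $2+\eps$ & $O^*(\sqrt{\log n})$ & $\tO(\alpha n)$\\
\cite{GG25} & $O(\log\log n)$ & $O^*(1)$ & $\tO(m+n)$\\
\cite{MPS26} & $(2+\eps)(i+1)$ & $O^*(\log^{1/(i+2)}n)$ & $\tO(m+n)$\\
\cref{thm:orient} & $1+\eps$, rounded up & $O(\log\log n)$ & $\tO(m+n^{1+\delta})$\\
\cref{thm:linear} & $2+\eps$ & $O^*(1)$ & $\tO(m+n)$\\\hline
\multicolumn{4}{|l|}{\textbf{Density-dependent coloring}}\\\hline
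\cite{GG25} & $O(\log\log n)$ & $O^*(1)$ & $\tO(m+n)$\\
\cite{MPS26} & $(2+\eps)(i+1)$ & $O^*(\log^{1/(i+2)}n)$ & $\tO(m+n)$\\
\cref{thm:color} & $2+\eps$ & $O^*(1)$ & $\tO(m+n^{1+\delta})$\\\hline
\multicolumn{4}{|l|}{\textbf{Densest subgraph}}\\\hline
\cite{GLM19} & $1+\eps$ & $O^*(\sqrt{\log n})$ & $\tO(m+n^{1+\delta})$\\
\cite{MPS26} & $(2+\eps)(i+1)$, $i\le2$ & $O^*(\log^{1/(i+2)}n)$ & $\tO(m+n^{1+\delta})$\\
\cref{thm:dense} & $1+\eps$ & $O(\log\log n)$ & $\tO(m+n^{1+\delta})$\\
\cref{thm:linear} & $1+\eps$ & $O^*(1)$ & $\tO(m+n)$\\\hline
\multicolumn{4}{|l|}{\textbf{$k$-core decomposition}}\\\hline
\cite{GLM19} & $2+\eps$ & $O^*(\sqrt{\log n})$ & $\tO(m+n^{1+\delta})$\\
\cite{MPS26} & $(2+\eps)(i+1)$ & $O^*(\log^{1/(i+2)}n)$ & $\tO(m+n^{1+\delta})$\\
\cref{thm:core} & $2+\eps$ & $O(\log\log n)$ & $\tO(m+n^{1+\delta})$\\\hline
\end{tabular}
\caption{Old and new bounds. $O^*$ hides $\poly(\log\log n)$ factors. A
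$\beta$-approximate coloring uses at most $\beta\alpha+1$ colors.}
\label{tab:summary}
\end{table}

\begin{result}
In $O(\log\log n)$ sublinear MPC rounds, one can compute an orientation of out-degree
at most $\lceil(1+\eps)\alpha\rceil$, a $(1+\eps)$-approximate densest subgraph, and a
$(2+\eps)$-approximate $k$-core decomposition. In $\poly(\log\log n)$ rounds, one can
compute a coloring with at most $(2+\eps)\alpha+1$ colors.
\end{result}

The factor $2$ is a natural limit in both places where it appears. The clique
$K_{2\alpha+1}$ needs $2\alpha+1$ colors, and approximating the largest coreness within
a constant factor below $2$ is P-complete~\cite{AM84}. For coreness, we also prove a
matching conditional bound on the number of rounds. It does not assume component stability.

\begin{result}
Under the 1-vs-2-cycles conjecture, no sublinear MPC algorithm with polynomial global
memory computes an $O(1)$-approximate $k$-core decomposition in $o(\log\log n)$ rounds.
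\end{result}

\noindent\textbf{Remark on global memory.}
Result~1 uses $\tO(m+n^{1+\delta})$ global memory. \Cref{sec:linear} reduces this to
$\tO(m+n)$ for densest subgraph and for $(2+\eps)$-approximate orientation, in
$\poly(\log\log n)$ rounds. Our coloring algorithm uses more global memory than those
of~\cite{GG25,MPS26}.

\subsection{An outline of our approach}

\subsubsection{Outline of \cite{GG25,MPS26}}
Both papers simulate the peeling algorithm of Barenboim and Elkin~\cite{BE08}. To keep
neighborhoods small during exponentiation, each vertex repeatedly prunes its
$O(\alpha)$ heaviest branches. A pruned edge is never recovered, so each pruning step
adds $O(\alpha)$ to the out-degree. The tradeoff of~\cite{MPS26} comes from pruning
less often.

\subsubsection{Balancing with delays}
We start from a load-balancing process instead of peeling. Let $k$ be a guess for the
density. Every vertex has a \emph{level}, which behaves like the length of a queue. In
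each step, every edge is sent to its endpoint of lower level. A level rises by $1/k$
for each edge received and falls by slightly more than $1$. If no subgraph has density
above $k$, all levels stay $O(\log n)$. The average of $O(\log n)$ steps is then a
fractional orientation with loads at most $(1+O(\eps))k$.

The difficulty is that a vertex reads all its neighbors in every step. We therefore
group the steps into phases of length $h\approx\log n/\log\log n$. Each vertex sorts
its neighbors into classes $0,\dots,\log h$, starting with all of them in the top
class, and follows three rules.
\begin{enumerate}
\item \emph{Delay.} A neighbor of class $c$ is read with a delay of $2^c-1$ steps. The
vertex counts every edge that, given this old information, might be sent to it.
\item \emph{Discount.} An edge of class $c\ge1$ is counted with weight only
$\eps2^{-2^c}$. This compensates for the overcounting, so levels remain bounded.
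\item \emph{Promotion.} When such an edge is counted, it moves to class $c-1$ at the
end of the phase, unless the vertex was badly overloaded in that step.
\end{enumerate}

The output uses only the steps in which an edge was counted at full weight. The key
point is that \emph{an edge can be promoted only $O(\log\log n)$ times}. With a
sufficiently large multiple of $\log\log n$ phases, each edge is therefore counted at
full weight in almost all steps. A loss that pruning would charge to the out-degree is
here charged to a small fraction of the time.

A vertex that is not badly overloaded promotes few edges. After sampling, it has only
$(\log n)^{O(2^c)}$ neighbors in each class $c$ below the top one. Reading one of them
goes back $2^c$ steps in time, so a whole phase depends on only $(\log n)^{O(h)}$
vertices. A promotion merely halves a delay, so these neighborhoods can be updated in
$O(1)$ rounds per phase.

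\subsubsection{Application to densest subgraph}
If some level grows too large, then the proof that levels stay bounded must fail. It
can fail only if the vertices above some level, at some time, induce a subgraph of
density greater than $k$. So it suffices to inspect these sets.

\subsubsection{Application to $k$-core decomposition}
Low levels alone do not certify low coreness, so we add a peeling stage. Each vertex
permanently keeps the part of each edge that the fractional orientation gave it, and
watches only for the removal of the other parts. The removal of a vertex then affects
only $\poly(\log n)$ others. We show that a process with such small fan-out can be
simulated exactly, even when its fan-in is large.

\subsection{Related work}
The closest works are~\cite{GG25,MPS26}. Sending edges to lightly loaded endpoints is
the usual multiplicative-weights approach to densest subgraph~\cite{BGM14,BGP20}.
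Viewing levels as queues with a Lyapunov function is also standard~\cite{TE92}.
Promotion is similar in spirit to Clarkson's reweighting of violated
constraints~\cite{Cla95}. The new ingredient is the combination of delay, discount,
and promotion.

Several auxiliary steps adapt known ideas. Sampling edges to estimate loads
follows~\cite{GU19,GLM19}. Counting paths to bound dependency sets, increasing the
memory budget as the graph shrinks, and the reduction from coloring to layers come
from~\cite{GG25}. Rounding by repeated degree splitting appears in~\cite{SV20}, and we
use the path contraction of~\cite{GHK17}. The cycle shrinking in our lower bound
follows~\cite{BDE19}. For forests, an orientation of out-degree $2$ in $O(\log\log n)$
rounds was already known~\cite{GLMPU23}.

\subsection{Open problems}
We do not know how to get $O(\log\log n)$ rounds together with near-linear global
memory, or $O(\log\log n)$ rounds for coloring. Our lower bound covers only coreness.
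The question in~\cite{MPS26} about matching and set cover also remains open. Our
counting argument uses the fact that an edge has only two places to go, and it has no
obvious analogue for those problems.

\section{Preliminaries}

\subsection{Basic notation}
Let $G=(V,E)$ be a simple graph with at least one edge. We write $\lg$ for $\log_2$,
and $\tO$ hides $\poly(\log n)$ factors. We use $n$ only as an upper bound on $|V|$,
and assume it is a sufficiently large power of two. The parameters $\eps$ and $\delta$
are constants unless stated otherwise, and $K$ is a sufficiently large constant. ``With
high probability'' (whp) means with probability $1-n^{-c}$ for any desired constant $c$.

The \emph{density} of a nonempty set $S\subseteq V$ is $|E(S)|/|S|$, and $\rho^*$ is
the largest density. We write $\alpha$ for the smallest maximum out-degree of an
orientation, so $\rho^*\le\alpha$. The \emph{coreness} $\core(v)$ is the largest minimum
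degree of a subgraph containing $v$. A \emph{$\beta$-approximate $k$-core decomposition}
gives every $v$ a number in $[\core(v)/\beta,\core(v)]$.

\begin{definition}[Fractional orientation]
A fractional orientation gives each edge $e=uv$ two \emph{shares} $x_{e,u},x_{e,v}\ge0$
that sum to $1$. The \emph{load} of $v$ is $\load(v)=\sum_{e\ni v}x_{e,v}$.
\end{definition}
If all loads are at most $k$, then $\rho^*\le k$.

\begin{definition}[Sparse set]
For $S\subseteq L\subseteq V$, let $e_L(S)$ be the number of edges with an endpoint in
$S$ and no endpoint in $L\setminus S$. The set $L$ is \emph{$k$-sparse} if
$e_L(S)\le k|S|$ for all $S\subseteq L$.
\end{definition}
In particular, $V$ is $k$-sparse exactly when $\rho^*\le k$.

\begin{definition}[Partial layer assignment \cite{GG25}]
A partial layer assignment of out-degree $d$ gives each vertex a layer in
$\{1,2,\dots\}\cup\{\infty\}$, so that a vertex in a finite layer has at most $d$
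neighbors in its own or higher layers.
\end{definition}

\subsection{MPC and LOCAL primitives}
Sorting, prefix sums, aggregation by key, and fetching records by key take $O(1)$ MPC
rounds with linear global memory~\cite{GSZ11}. In a digraph of out-degree at most
$D\ge2$, exponentiation collects all walks of at most $r$ arcs in $O(\log r)$ rounds,
provided $D^{O(r)}\le n^{\delta}$. This lets us simulate $r$ rounds of the LOCAL model,
in which vertices exchange messages with their neighbors. We use two randomized LOCAL
algorithms, both correct whp.

\begin{lemma}[\cite{GS17}; see {\cite[Corollary 2.3]{GHK17}}]\label{lem:sinkless}
In $O(\log\log n)$ LOCAL rounds, a multigraph can be oriented so that every vertex of
degree at least $3$ has an outgoing edge.
\end{lemma}

\begin{lemma}[\cite{HKNT22}]\label{lem:list}
If every vertex $v$ has a list of at least $\deg(v)+1$ colors, then a proper coloring
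from the lists can be found in $O(\log^3\log n)$ LOCAL rounds.
\end{lemma}

\subsection{Concentration inequality}
\begin{lemma}[Chernoff bound]\label{lem:chernoff}
Let $X$ be a sum of independent random variables in $[0,1]$, let $y\ge\mathbb E X$, and
let $\eps\in(0,1]$. Then $\Pr[|X-\mathbb EX|>\eps y]\le2e^{-\eps^2y/3}$.
\end{lemma}

\section{The delayed-balancing meta algorithm}\label{sec:meta}

\subsection{Algorithm overview}
\Cref{alg:balance} takes a density guess $k\ge1/4$, an accuracy $\eps\in[1/\lg n,1/10]$,
a phase length $h\ge2$ that is a power of two, and a number of steps $H\le\lg^5n$ that
is a multiple of $h$. We take $k$ and $\eps$ to be rationals with $O(\log n)$ bits. Set
\[
w=1/\eps,\qquad \mu=1+5\eps,\qquad C=\lg h,\qquad
p=\min\Bigl\{1,\frac{K\lg n}{\eps^2k}\Bigr\},\qquad M=\lg^{16}n.
\]
Each ordered pair $(v,u)$ of adjacent vertices has a \emph{class}
$c(v,u)\in\{0,\dots,C\}$. Class $c$ has \emph{delay} $d_c=2^c-1$ and \emph{weight}
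$\gamma_c$, where $\gamma_0=1$ and $\gamma_c=\eps2^{-2^c}$ for $c\ge1$.

Each vertex $v$ has a \emph{level} $\ell_t(v)\ge0$ at time $t$. Write $v\prec_tu$ if
$\ell_t(v)<\ell_t(u)$, or if the levels are equal and $v$ has the smaller identifier.
We then call $v$ the \emph{lower endpoint} of the edge $vu$. A neighbor $u$, with
$c=c(v,u)$, is a \emph{candidate} of $v$ at step $t$ if
\begin{equation}\label{eq:cand}
c=0\ \text{ and }\ v\prec_tu,\qquad\text{or}\qquad
c\ge1\ \text{ and }\ \ell_{t-d_c}(v)\le\ell_{t-d_c}(u)+2wd_c .
\end{equation}

\begin{algorithm}[ht]
\caption{\Balance$(G,k,\eps,h,H)$}\label{alg:balance}
\begin{algorithmic}[1]
\State $\ell_t(v)\gets0$ for all $v$ and $t\le0$; \ $c(v,u)\gets C$ for all pairs
\For{$t=0,1,\dots,H-1$}
  \State sample each pair $(v,u)$ independently with probability $p$
  \For{each vertex $v$ in parallel}
    \State $A_t(v)\gets$ the set of all candidates of $v$, sampled or not
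    \State $\ha_t(v)\gets\frac1{pk}\sum\gamma_{c(v,u)}$, over all $u\in A_t(v)$ with $(v,u)$ sampled
    \State $\ell_{t+1}(v)\gets\max\{0,\ \ell_t(v)+\min\{\ha_t(v),w\}-\mu\}$
    \If{$\ha_t(v)\le w$} \Comment{otherwise $v$ is \emph{saturated} at step $t$}
      \State $v$ \emph{pays} for each edge $vu$ with $u\in A_t(v)$ and $c(v,u)=0$
      \State \emph{mark} each pair $(v,u)$ with $u\in A_t(v)$ and $c(v,u)\ge1$
    \EndIf
  \EndFor
  \If{$h$ divides $t+1$} \Comment{end of a phase}
    \State decrease the class of each marked pair by one, and erase all marks
  \EndIf
\EndFor
\State $U\gets\{v:\ell_H(v)\le\eps H\}$
\State for each edge $e$ of $G[U]$, let $x_{e,v}$ be the fraction of the payments for $e$ made by $v$
\State\Return $U$, $x$, and all levels
\end{algorithmic}
\end{algorithm}

A \emph{level set} of $L\subseteq V$ is a set $\{v\in L:\ell_t(v)\ge\sigma\}$, for some
time $t$ and real $\sigma$.

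\begin{theorem}\label{thm:meta}
Let $h$ be the largest power of two with $M^{2h}\le n^{\delta/2}$, and let $H$ be the
smallest multiple of $h$ with $H\ge2\eps^{-3}\lg n$. Then whp the output of \Balance{}
satisfies the following.
\begin{itemize}
\item[(P1)] $x$ is a fractional orientation of $G[U]$ with loads at most $(1+28\eps)k$.
Every nonzero share is at least $1/H$.
\item[(P2)] $U$ contains every $k$-sparse set.
\item[(P3)] If $U\ne V$, then some level set of $V$ has density greater than $k$.
\end{itemize}
The algorithm runs in $O(\eps^{-3}\log\log n)$ MPC rounds, with $O(n^\delta)$ local
memory and $\tO(m+n^{1+\delta})$ global memory.
\end{theorem}

When $k\le K\eps^{-2}\lg n$, we have $p=1$ and the algorithm is deterministic.

\subsection{Proof of \cref{thm:meta}}
We bound the levels, then count the unpaid steps, and then give the MPC
implementation. These three parts hold for all allowed $h$ and $H$, which we use again
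in \cref{sec:linear}.

Let $a_t(v)=\frac1k\sum_{u\in A_t(v)}\gamma_{c(v,u)}$. The sets $A_t(v)$ and the classes
at step $t$ are determined by the samples of earlier steps. Condition on those samples.
If $p<1$, apply \cref{lem:chernoff} to $pk\,\ha_t(v)$ with $y=pk\max\{a_t(v),1\}$. It
follows that whp, for all $v$ and $t$,
\begin{equation}\label{eq:acc}
\ha_t(v)\le(1+\eps)a_t(v)+\eps\qquad\text{and}\qquad
a_t(v)\le\frac{\ha_t(v)+\eps}{1-\eps}.
\end{equation}
If $p=1$, this is trivial. We assume \eqref{eq:acc} from now on.

\subsubsection{Bounds on levels}
Let $g_t(v)=\exp(\eps^2\ell_t(v))$.

\begin{lemma}\label{lem:cand}
If $v\prec_tu$, then $u\in A_t(v)$. If $u\in A_t(v)$ and $c=c(v,u)\ge1$, then
$\gamma_c\,g_t(v)\le\eps\,g_t(u)$.
\end{lemma}
\begin{proof}
A level changes by at most $w$ per step. So $\ell(v)-\ell(u)$ changes by at most
$2wd_c$ in $d_c$ steps, and the first claim follows from \eqref{eq:cand}. In the same
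way, a candidate $u$ of class $c\ge1$ satisfies $\ell_t(v)\le\ell_t(u)+4wd_c$. Hence
$g_t(v)\le e^{4\eps d_c}g_t(u)\le2^{2^c}g_t(u)$.
\end{proof}

\begin{lemma}\label{lem:potential}
Let $L\subseteq V$, and suppose that every level set $S$ of $L$ has $e_L(S)\le k|S|$.
Then $\Phi_t:=\sum_{v\in L}g_t(v)\le(t+1)|L|$ for all $0\le t\le H$.
\end{lemma}
\begin{proof}
Fix $t<H$, and drop the subscript from $g_t$, $a_t$, and $\ha_t$. We first show that
\begin{equation}\label{eq:drift}
\sum_{v\in L}g(v)a(v)\le(1+\eps)\Phi_t .
\end{equation}
Consider the contribution of one edge $e$ to $k\sum_{v\in L}g(v)a(v)$. If $e$ has
exactly one endpoint $v$ in $L$, it contributes at most $g(v)$. Suppose that both
endpoints are in $L$ and $v\prec_tu$. The contribution through $v$ is at most $g(v)$.
There is a contribution through $u$ only if $c(u,v)\ge1$, and then it is at most
$\eps g(v)$ by \cref{lem:cand}. In both cases $e$ contributes at most
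$(1+\eps)\min_{z\in e\cap L}g(z)$. With $S_y=\{v\in L:g(v)>y\}$, we have
\[
\sum_{e:\,e\cap L\ne\emptyset}\ \min_{z\in e\cap L}g(z)
=\int_0^\infty e_L(S_y)\,dy\le k\int_0^\infty|S_y|\,dy=k\Phi_t .
\]
This proves \eqref{eq:drift}.

Now let $f=\min\{\ha(v),w\}-\mu$, so that $g_{t+1}(v)\le1+g(v)e^{\eps^2f}$. We have
$|\eps^2f|\le1$ and $f^2\le w\,\ha(v)+\mu^2$. Using $e^z\le1+z+z^2$ for $|z|\le1$, and
then \eqref{eq:acc}, we get
\[
e^{\eps^2f}\le1+\eps^2\bigl((1+\eps)\ha(v)+\eps^2\mu^2-\mu\bigr)
\le1+\eps^2\bigl((1+\eps)^2a(v)+1.4\eps-\mu\bigr).
\]
Multiply by $g(v)$, sum over $L$, and apply \eqref{eq:drift}. Since
$(1+\eps)^3+1.4\eps\le\mu$, the result is $\Phi_{t+1}\le|L|+\Phi_t$. Finally,
$\Phi_0=|L|$.
\end{proof}

\subsubsection{Bounds on unpaid steps}
\begin{lemma}\label{lem:unpaid}
For each edge, there are at most $2h\lg h$ steps in which its lower endpoint is not
saturated and yet does not pay for it.
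\end{lemma}
\begin{proof}
Consider such a step $t$, and let $v\prec_tu$ be the endpoints. By \cref{lem:cand},
$u\in A_t(v)$. Since $v$ does not pay, $c(v,u)\ge1$. So $(v,u)$ is marked, and its class
decreases at the end of the phase. Classes never increase, so each of $c(v,u)$ and
$c(u,v)$ decreases at most $C=\lg h$ times. Hence all such steps lie in at most
$2\lg h$ phases.
\end{proof}

\subsubsection{Space and round complexities}
We draw the samples for all steps in advance. Phase $j\ge0$ consists of the steps
$jh,\dots,(j+1)h-1$. Define a digraph $\Gamma_j$ as follows. A pair $(v,u)$ is an arc if
its class $c$ during phase $j$ is below $C$ and it is sampled at some step $t\ge jh$.
The \emph{length} of this arc is $2^c\le h/2$. Let $\cW_j(v)$ be the set of walks in
$\Gamma_j$ that start at $v$ and have total length at most $h$.

\begin{lemma}\label{lem:size}
Whp, $|\cW_j(v)|\le M^h$ for all $j$ and $v$.
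\end{lemma}
\begin{proof}
Fix $v$ and $c<C$, and let $\lambda=2^c$. A pair $(v,u)$ enters class $c$ only after
being marked in class $c+1$. In a step where $v$ is not saturated, \eqref{eq:acc} gives
$a_t(v)\le2w$. So in one step $v$ marks at most $2wk/\gamma_{c+1}=2k\eps^{-2}4^\lambda$
pairs of class $c+1$. Therefore at most $2Hk\eps^{-2}4^\lambda$ pairs $(v,u)$ ever have
class $c$.

Condition on the samples before phase $j$. They determine the classes in that phase,
and the bound just proved for those classes uses \eqref{eq:acc} only at earlier steps.
Each pair of class $c$ is then an arc of $\Gamma_j$ independently, with probability at
most $Hp$. The expected number of arcs of length $\lambda$ out of $v$ is thus at most
\[
2H^2pk\,\eps^{-2}4^\lambda\le2K4^\lambda\lg^{15}n .
\]
By \cref{lem:chernoff}, whp the actual number is at most twice this bound, and so at
most $(M/2)^\lambda$.

An integer $r\ge1$ can be written as an ordered sum of positive integers in $2^{r-1}$
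ways. So at most $2^{r-1}(M/2)^r=M^r/2$ walks from $v$ have length exactly $r$. Summing
over $r\le h$ and adding the empty walk proves the lemma.
\end{proof}

\begin{lemma}\label{lem:mpc}
If $M^{2h}\le n^{\delta/2}$, then whp \Balance{} can be run in $O(H/h)$ rounds, with
$O(n^\delta)$ local memory and $\tO(m+|V|M^{2h})$ global memory.
\end{lemma}
\begin{proof}
We store $\cW_j(v)$ on a machine responsible for $v$. The digraph $\Gamma_0$ has no
arcs, so $\cW_0(v)$ is trivial. It suffices to simulate phase $j$ and compute
$\cW_{j+1}$ in $O(1)$ rounds. Every level fits in $O(1)$ words.

\emph{Simulating the phase.} Let $t_0=jh$. All levels up to time $t_0$ are known. For
every $v$ and every step $t$ of the phase, add up the terms of $\ha_t(v)$ that come from
pairs whose class $c$ satisfies $t-d_c\le t_0$. This is one aggregation over $O(mh)$
items. Since $d_C=h-1$, it covers all pairs of class $C$.

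Any other term of $\ha_t(v)$ comes from an arc $(v,u)$ of $\Gamma_j$. If the arc has
length $\lambda$, the term is determined by $\ell_{t+1-\lambda}(v)$ and
$\ell_{t+1-\lambda}(u)$. So for $1\le s\le h$, the level $\ell_{t_0+s}(v)$ is determined
by the precomputed sums at $v$, the earlier levels of $v$, and the values
$\ell_{t_0+s-\lambda}(u)$ for arcs $(v,u)$ of length $\lambda<s$. By induction on $s$,
it is determined by the levels at time $t_0$, the precomputed sums, and the sample bits
along the walks from $v$ of length less than $s$.

The machine of $v$ fetches these data for all walks in $\cW_j(v)$. It computes the
levels of $v$ and the steps at which $v$ is saturated. Every edge then fetches this
information for its two endpoints, for this phase and the previous one. From it, the
edge computes its payments, marks, and new classes.

\emph{Updating the walks.} An arc of $\Gamma_{j+1}$ is of one of two kinds. It may be an
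arc of $\Gamma_j$, where its length was at most twice as large. Otherwise it is
\emph{new}: it has just left class $C$, and has length $h/2$.

A walk in $\cW_{j+1}(v)$ has at most two new arcs. They separate it into at most three
walks of $\Gamma_j$, each of length at most $2h$ in $\Gamma_j$. Arcs of $\Gamma_j$ have
length at most $h/2$, so each of these three walks can be cut greedily into at most four
pieces of length at most $h$ in $\Gamma_j$. The whole walk is thus a concatenation of at
most $14$ pieces. Each piece is a new arc or a walk that we have stored.

For each vertex $z$, start with the new arcs out of $z$ and the walks of $\cW_j(z)$ that
are still walks in $\Gamma_{j+1}$, including the empty walk. Four times, concatenate
each walk with every walk held at its last vertex. Throughout, discard duplicates and
walks of length more than $h$ in $\Gamma_{j+1}$. Since $14\le2^4$, this produces
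$\cW_{j+1}$. By \cref{lem:size}, each concatenation step creates at most $M^{2h}$ walks
per vertex.
\end{proof}

\subsubsection{Summary}
\begin{proof}[Proof of \cref{thm:meta}]
We have $h=\Theta(\log n/\log\log n)$, so \cref{lem:mpc} gives the round and memory
bounds. Also $h\le M$, and hence $2h\lg h\le2h\lg M\le\lg n\le\eps H$.

Suppose that $L$ satisfies the hypothesis of \cref{lem:potential}. Then each $v\in L$
has $\ell_H(v)\le\eps^{-2}\ln((H+1)n)\le\eps H$, so $L\subseteq U$. Taking $L$ to be a
$k$-sparse set gives (P2), and taking $L=V$ gives (P3).

For (P1), let $v\in U$. Summing the update rule over all steps gives
\[
\sum_{t<H}\min\{\ha_t(v),w\}\le\ell_H(v)+\mu H\le(1+6\eps)H .
\]
So $v$ is saturated in at most $2\eps H$ steps. In any other step it pays for at most
$k\,a_t(v)$ edges. By \eqref{eq:acc}, it makes at most
$\frac{1+7\eps}{1-\eps}kH\le(1+9\eps)kH$ payments in total.

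An edge is paid for at most once per step. By \cref{lem:unpaid}, each edge of $G[U]$ is
paid for in at least $H-4\eps H-2h\lg h\ge(1-5\eps)H$ steps. So $x$ is well defined, its
nonzero shares are at least $1/H$, and
$\load(v)\le\frac{1+9\eps}{1-5\eps}k\le(1+28\eps)k$.
\end{proof}

\section{Edge orientation}
In this section and the next three, all algorithms use $O(n^\delta)$ local memory and
$\tO(m+n^{1+\delta})$ global memory, and succeed whp. Running $O(\log n)$ guesses in
parallel does not change these bounds.

\subsection{Rounding}
The \emph{excess} of a vertex in an orientation is its out-degree minus its in-degree.
The next lemma is the path contraction of~\cite{GHK17}, in the form we need.

\begin{lemma}\label{lem:split}
For $\eta\in(0,1/2)$, a graph can be oriented in $\poly(1/\eta)\cdot\log\log n$ LOCAL
rounds so that every vertex $v$ has excess at most $\eta\deg(v)+6$.
\end{lemma}
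\begin{proof}
We maintain a multigraph whose edges represent edge-disjoint trails of the input graph.
Loops are oriented cyclically and removed. Split each vertex of degree $d$ into
$\lfloor d/3\rfloor$ vertices of degree $3$ and a remainder, and apply
\cref{lem:sinkless}. The vertex now owns at least $\lfloor d/3\rfloor$ outgoing edges. It
joins $\lfloor d/6\rfloor$ pairs of them, replacing each pair by one edge between the far
ends.

The degree drops to at most $2d/3+2$, and the length of a trail at most doubles. After
$O(\log(1/\eta))$ repetitions, at most $\eta\deg(v)+6$ trail ends lie at $v$, and trails
have length $\poly(1/\eta)$. Orient each trail consistently.
\end{proof}

\begin{lemma}\label{lem:round}
Let $\eps\in(0,1)$ and $\eps'=\eps/10^4$. Let $A\le\poly(\log n)$ be a positive integer.
Suppose we have a fractional orientation with loads at most $(1+\eps')A$ and nonzero
shares at least $1/\poly(\log n)$. Then we can compute an orientation of out-degree at
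most $\lceil(1+\eps)A\rceil$ in $O(\log\log n)$ rounds.
\end{lemma}
\begin{proof}
Call an edge \emph{split} if both its shares are positive. Each vertex has
$\poly(\log n)$ split edges. So for some $q=O(\log\log n)$, with $q\ge6$, we can round
all shares to multiples of $2^{-q}$ and keep the loads at most $(1+2\eps')A$.

We run one stage for each $\nu=2^{-q},2^{-q+1},\dots,1/2$. At its start, all shares are
multiples of $\nu$. Let $F$ be the graph of edges whose shares are odd multiples of
$\nu$. We orient $F$, and on each edge of $F$ move $\nu$ from the head's share to the
tail's share. All shares become multiples of $2\nu$, and the load of a vertex changes by
$\nu$ times its excess. At the end all shares are $0$ or $1$, and loads are out-degrees.

Choose $\eta=\Theta(\eps'/q)$ with $(1+\eta)^q\le1+\eps'$. Since
$\nu\deg_F(v)\le\load(v)$, a stage that uses \cref{lem:split} turns a load $y$ into at
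most $(1+\eta)y+6\nu$. All such stages together take $\poly(\log\log n)$ LOCAL rounds on
a graph of degree $\poly(\log n)$. Exponentiation simulates them in $O(\log\log n)$ MPC
rounds.

\emph{Case $A\ge12/\eps$.} Use \cref{lem:split} in every stage. The final loads are at
most $(1+\eps')((1+2\eps')A+6)\le(1+\eps)A$.

\emph{Case $A<12/\eps$.} We show how to reach out-degree $A+1\le\lceil(1+\eps)A\rceil$.
Use \cref{lem:split} for $\nu\le1/64$. The loads are then at most
$(1+\eps')((1+2\eps')A+6/32)<A+7/32$, and hence at most $A+6/32$. The graph $F_0$ of the
edges that are still split has degree at most $\Delta=32(A+1)=O(1)$.

In each of the five remaining stages, we choose a set $R\subseteq V$ and orient $F$ as
follows. Every vertex pairs up its edges of $F$, leaving one over if its degree is odd.
Every vertex of $R$ then breaks one of its pairs, if it has any, chosen uniformly at
random. The remaining pairs join the edges into trails, and at most three trail ends lie
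at any vertex. Orient closed trails cyclically. Treat the other trails as the edges of a
multigraph and apply \cref{lem:sinkless} with directions reversed, so that a vertex with
three ends has an incoming one. Now a vertex of odd degree has excess at most $1$. A
vertex of even degree has excess at most $2$, and excess $0$ if it is not in $R$.

Let $s(v)=(\load(v)-A)/\nu$. This integer has the same parity as $\deg_F(v)$. So its
value in the next stage is at most $\lfloor s(v)/2\rfloor+1$, and at most
$\lceil s(v)/2\rceil$ if $v\notin R$. In the first four stages, let $R$ contain each
vertex independently with probability $1/(2e\Delta)$, with fresh randomness each time.
Call the fourth set $R_4$. Initially $s\le6$, and the first three stages give $s\le4$,
$s\le3$, and $s\le2$. After the fourth stage, $s\le2$ on $R_4$ and $s\le1$ elsewhere. In
the fifth stage, take $R=V\setminus R_4$. This gives $s\le1$ everywhere, so all
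out-degrees are at most $A+1$.

It remains to bound the lengths of the trails. Fix the pairings before choosing the
random set and the broken pairs. A stretch of $\Lambda$ consecutive edges passes through
$\Omega(\Lambda)$ distinct vertices. In the first four stages, each of them breaks the
stretch independently with constant probability. So whp all trails have length
$O(\log n)$.

For the fifth stage, note that $F_0$ has at most $n(e\Delta)^r$ connected vertex sets of
size $r$. So whp every component of $F_0[R_4]$ has $O(\log n)$ vertices. A stretch of
$\Lambda\ge K\log n$ edges therefore passes through $\Omega(\Lambda/\log n)$ distinct
vertices of $R$, and whp all trails have length $O(\log^2n)$. In every stage, pointer
jumping finds the trails in $O(\log\log n)$ rounds. \Cref{lem:sinkless} is applied to a
multigraph of degree at most $3$, and is simulated within the same bound.
\end{proof}

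\subsection{The algorithm}
\begin{theorem}\label{thm:orient}
An orientation of out-degree at most $\lceil(1+\eps)\alpha\rceil$ can be computed in
$O(\log\log n)$ rounds.
\end{theorem}
\begin{proof}
For each $A=\lfloor(1+\eps/3)^j\rfloor\le2n$ in parallel, apply \cref{thm:meta} with
$k=A$ and a sufficiently small constant accuracy. Discard the run if $U\ne V$. If
$A\le\lg^2n$, apply \cref{lem:round} with $\eps/3$. Otherwise, orient each edge $e$ out
of its endpoint $v$ with probability $x_{e,v}$, independently, and use
\cref{lem:chernoff}. In both cases the out-degree is at most $\lceil(1+\eps/3)A\rceil$.
Return the best orientation found.

Some guess satisfies $\alpha\le A\le(1+\eps/3)\alpha$. For this guess $V$ is $A$-sparse,
so $U=V$ by (P2). The theorem follows from $(1+\eps/3)^2\le1+\eps$.
\end{proof}

\subsection{From orientations to layers}
Coloring and coreness both need a peeling order, which the next lemma provides.

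\begin{lemma}\label{lem:layers}
Let $1/4\le k\le\poly(\log n)$ and $\eps\le1/10$. In $O(\log\log n)$ rounds, we can
compute a partial layer assignment with $O(\log n)$ layers and out-degree
$(2+30\eps)k$ that is finite on every $k$-sparse set.
\end{lemma}
\begin{proof}
Obtain $U$ and $x$ from \cref{thm:meta}. Starting from $S_0=U$, define
\[
\delta_i(v)=\deg_G(v)-\sum_{u\in U\setminus S_i:\ uv\in E}x_{uv,u},\qquad
S_{i+1}=\{v\in S_i:\delta_i(v)>(2+30\eps)k\}.
\]
Run $O(\log n)$ iterations. Put $S_i\setminus S_{i+1}$ in layer $i+1$, and all other
vertices in layer $\infty$. Every neighbor of $v$ in $S_i\cup(V\setminus U)$ contributes
$1$ to $\delta_i(v)$, and no neighbor contributes a negative amount. So the out-degree is
as claimed.

\emph{Progress.} Let $L$ be $k$-sparse, so that $L\subseteq U$, and let $X=S_i\cap L$.
For $v\in X$,
\[
\delta_i(v)=\load(v)+\sum_{u\in S_i:\ uv\in E}x_{uv,u}+|\{u\notin U:uv\in E\}|.
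\]
Sum the last two terms over $v\in X$. An edge inside $X$ contributes exactly $1$. An edge
from $X$ to $V\setminus L$ contributes at most $1$, and no other edge contributes. Hence
\[
\sum_{v\in X}\delta_i(v)\le(1+28\eps)k|X|+e_L(X)\le(2+28\eps)k|X|.
\]
It follows that $|S_{i+1}\cap L|\le\frac{2+28\eps}{2+30\eps}|X|$. So $O(\log n)$
iterations remove all of $L$.

\emph{Simulation.} On $U$, draw an arc $u\to v$ if $u=v$ or $x_{uv,u}>0$. By (P1), the
out-degrees are at most some $D=\poly(\log n)$. Let $B=n^{\delta/4}$, and choose
$h'=\Theta(\log n/\log\log n)$ with $D^{h'}\le B$. We simulate $h'$ iterations at a time.

Consider the circuit with nodes $(v,i)$ for $v\in U$ and $0\le i\le h'$, and a wire from
$(u,i)$ to $(v,i+1)$ for each arc $u\to v$. Node $(v,i)$ records whether $v$ survives $i$
more iterations. For $i\ge1$, its value is determined by the value of $(v,i-1)$ and a
weighted sum of its other inputs.

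Let $\omega(z)$ be the number of paths from time $0$ to node $z$, so that
$1\le\omega(z)\le nB$. Define the \emph{rank} of $z$ as $\lfloor\log_B\omega(z)\rfloor$.
There are $O(1/\delta)$ ranks, and ranks never decrease along wires. The values $\omega$
of the ancestors of $z$ at any one time sum to at most $\omega(z)$. Therefore $z$ has
fewer than $B$ ancestors of its own rank at each time, and at most $h'B$ in total.

Once, at the start, every vertex lists the walks of at most $h'$ arcs that leave it. This
takes $O(\log h')$ rounds. By sorting these lists, we compute all ranks and give each
node its ancestors of equal rank, together with the wires among them.

To evaluate the circuit, process the ranks in increasing order. First, each node of the
current rank aggregates its inputs of lower rank, which are already known. Then each such
node fetches these aggregates for its ancestors of equal rank, along with the values of
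those at time $0$, and evaluates itself locally. So $h'$ iterations take $O(1/\delta)$
rounds, and all iterations take $O(\log\log n)$ rounds.
\end{proof}

\section{Coloring}
We use the reduction from coloring to layers of~\cite{GG25}.

\begin{theorem}\label{thm:color}
A proper coloring with at most $(2+\eps)\alpha+1$ colors can be computed in
$\poly(\log\log n)$ rounds.
\end{theorem}
\begin{proof}
For each power $k$ of $1+\eps$ in $[1,2n]$, split the vertices uniformly at random into
$s=\max\{1,\lfloor\eps^2k/(K\lg n)\rfloor\}$ parts, and delete the edges between parts.
Apply \cref{lem:layers} to the remaining graph with $k'=(1+\eps)k/s=O(\log n)$. If
$k\ge\alpha$, then whp every vertex keeps at most $k'$ of its outgoing edges in a fixed
optimal orientation. In that case $V$ is $k'$-sparse, and all layers are finite. Keep the
smallest $k$ for which all layers are finite, so that $k\le(1+\eps)\alpha$.

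Let $d=\lfloor(2+30\eps)k'\rfloor$, and give each part its own $d+1$ colors. Color the
layers from the highest down. After excluding the colors of its neighbors in higher
layers, a vertex has more colors left than neighbors in its own layer. So
\cref{lem:list} colors one layer in $r=O(\log^3\log n)$ LOCAL rounds.

Draw arcs from each vertex to its at most $d$ neighbors in its own or higher layers. In a
block of $b$ consecutive layers, the color of a vertex is determined by the random bits
and previously fixed colors within directed distance $b(r+1)$. For a suitable
$b=\Theta(\log n/(r\log\log n))$, this neighborhood fits on a machine and can be
collected in $O(\log\log n)$ rounds. There are $\poly(\log\log n)$ blocks.

The number of colors is $s(d+1)\le(2+O(\eps))\alpha+1$. Rescaling $\eps$ completes the
proof.
\end{proof}

\section{Densest subgraph}
\begin{theorem}\label{thm:dense}
A set of density at least $\rho^*/(1+\eps)$ can be computed in $O(\log\log n)$ rounds.
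\end{theorem}
\begin{proof}
Assume $\eps<1/28$. Apply \cref{thm:meta} in parallel for all $k=(1+\eps)^j/4\le n$ with
$j\ge0$. For each run and each time $t$, sort the vertices by $\prec_t$ and assign every
edge to its lower endpoint. Suffix sums then give the densities of all level sets of $V$
in $O(1)$ rounds. Return the densest level set found.

Let $k$ be the largest guess with $(1+28\eps)k<\rho^*$. It exists because
$\rho^*\ge1/2$. In this run $U\ne V$, since otherwise (P1) would give
$\rho^*\le(1+28\eps)k$. By (P3), some level set has density greater than
$k\ge\rho^*/((1+\eps)(1+28\eps))$. Rescaling $\eps$ completes the proof.
\end{proof}

\section{$k$-core decomposition}

\subsection{The algorithm}
\begin{theorem}\label{thm:core}
A $(2+\eps)$-approximate $k$-core decomposition can be computed in $O(\log\log n)$
rounds.
\end{theorem}
\begin{proof}
For each $k=(1+\eps)^j\le2n$ with $j\ge0$, do the following in parallel. Obtain $G'$ by
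keeping each edge independently with probability $p=\min\{1,K\lg n/(\eps^2k)\}$. Apply
\cref{lem:layers} to $G'$ with $k'=(1+\eps)pk=O(\log n)$. Call a vertex \emph{peeled} if
it receives a finite layer.

First, every vertex of $L=\{v:\core(v)\le k\}$ is peeled. Repeatedly deleting a vertex of
degree at most $k$ from $G$ deletes exactly $L$. Orient each edge that meets $L$ out of
the endpoint deleted first. All tails lie in $L$, and all out-degrees are at most $k$. By
\cref{lem:chernoff}, whp the out-degrees in $G'$ are at most $k'$. For $S\subseteq L$,
every edge counted by $e_L(S)$ has its tail in $S$. So $L$ is $k'$-sparse in $G'$, and
the claim follows.

Second, let $\kappa=(2+31\eps)(1+\eps)k/(1-\eps)$. No vertex of
$Q=\{v:\core(v)\ge\kappa\}$ is peeled. Indeed, $G[Q]$ has minimum degree at least
$\kappa$. So whp $G'[Q]$ has minimum degree at least $(1-\eps)p\kappa>(2+30\eps)k'$. If
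$Q$ contained a peeled vertex, then one in the lowest layer would violate the out-degree
bound.

Isolated vertices output $0$. For any other vertex $v$, let $k$ be the smallest guess at
which $v$ is peeled, and output $y=\max\{1,k/(1+\eps)\}$. The first claim gives
$y\le\core(v)$, and the second gives $\core(v)<\kappa\le(2+O(\eps))y$. Rescaling $\eps$
completes the proof.
\end{proof}

\subsection{A matching conditional lower bound}
The \emph{1-vs-2-cycles conjecture} concerns MPC algorithms with polynomial global memory
and $O(n^{\delta'})$ local memory, for any constant $\delta'<1$. It states that they need
$\Omega(\log n)$ rounds to distinguish one $n$-cycle from two $(n/2)$-cycles with
probability $1-n^{-\Omega(1)}$; see~\cite{BDE19,GKU19}.

\begin{theorem}
Assume the 1-vs-2-cycles conjecture, and let $\beta\ge1$ and $\delta<1$ be constants. No
MPC algorithm with $O(n^\delta)$ local memory and polynomial global memory computes a
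$\beta$-approximate $k$-core decomposition whp in $o(\log\log n)$ rounds.
\end{theorem}
\begin{proof}
Suppose that such an algorithm exists. Let $q=\lfloor3\beta\rfloor+1$ and
$D=\lfloor\zeta\lg n\rfloor$, for a small constant $\zeta>0$. Let $F$ be a graph of
maximum degree at most $2$ on at most $n$ vertices, and let $R\subseteq V(F)$. We first
show how one call to the algorithm finds all distances $\dist_F(v,R)$ that are at most $D$.

For $v\in V(F)$ and $0\le i\le D$, create a group $Z(v,i)$ of $q^{D-i}$ vertices. For
$i\ge1$ and each $u$ equal or adjacent to $v$, join every vertex of $Z(v,i)$ to $q$
vertices of $Z(u,i-1)$, using each vertex of $Z(u,i-1)$ once. For $v\in R$, put every
vertex of $Z(v,0)$ in its own $(q+1)$-clique.

The cliques and the groups $Z(v,i)$ with $\dist_F(v,R)\le i$ induce a subgraph of minimum
degree at least $q$. The other groups can be deleted in order of increasing $i$, and each
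of their vertices has degree at most $3$ when it is deleted. Since $q/\beta>3$, the
approximation tells us whether $\dist_F(v,R)\le i$. The graph can be built in $O(1)$
rounds, and we pad it to at least $n$ vertices. It has $n^{1+O(\zeta)}$ vertices, so for
small $\zeta$ the call uses $O(n^{\delta'})$ local memory with $\delta'<1$.

Now let $F$ be the input of the cycle problem. Put each vertex in $R$ independently with
probability $D^{-1/2}$. Make parallel calls for $R$ and, for each bit position and bit
value, for the vertices of $R$ whose identifier has that value in that position. Every
vertex within distance $D$ of $R$ learns whether it has a unique nearest vertex in $R$,
and if so which one. Contract it into that vertex, and remove loops and parallel edges.
This preserves the number of components and the degree bound.

The surviving vertices are those of $R$, at most $|R|$ tied vertices, and those at
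distance more than $D$ from $R$. A vertex in a component of size at least $D$ is of the
last kind with probability at most $e^{-\sqrt D}$. So if $F$ had $n'$ vertices, at most
$3n'/\sqrt D+2D$ survive in expectation. After $O(\log n/\log\log n)$ repetitions, the
expected size is $O(\log n)$. With probability $1-n^{-\Omega(1)}$, the graph then fits on
one machine. The total number of rounds is $o(\log n)$, contradicting the conjecture.
\end{proof}

\section{Near-linear global memory}\label{sec:linear}
We now run \Balance{} with short phases, and recurse on the few vertices whose levels
become large. As in~\cite{GG25,MPS26}, the memory per vertex grows as the graph shrinks.

\begin{lemma}\label{lem:linear}
For any $k\ge1/4$, whp we can find either a set of density greater than $k$ or a
fractional orientation with loads at most $(1+\eps)k$. This takes $O((\log\log n)^6)$
rounds, $O(n^\delta)$ local memory, and $\tO(m+n)$ global memory.
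\end{lemma}
\begin{proof}
First give each edge that meets a vertex of degree at most $k$ to such a vertex, and
delete these vertices. At most $\min\{n,2m/k\}$ vertices remain. Let
$\eta=\eps/(K\lceil\lg\lg n\rceil)$. The algorithm proceeds in stages. The graph of each
stage is a disjoint union of copies of induced subgraphs of $G$.

\emph{One stage.} A stage has a graph $J$ with $N$ vertices and a budget $b$, where
initially $b=\lceil64\lg\lg n\rceil$. Let $h$ be the largest power of two with
$M^{2h}\le2^b$, so that $h\ge2$. Let $W=\lceil b/\eta^3\rceil$, and let $H$ be the
smallest multiple of $h$ with $H\ge W/\eta$. Note that $2h\lg h\le\eta H$.

Compute the levels and payments of \Balance$(J,k,\eta,h,H)$, so that now $w=1/\eta$ and
$\mu=1+5\eta$. If some level set has density greater than $k$, then so does its part in
one of the copies. We return that part and stop. Otherwise, define
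$S_{t,\sigma}=\{v:\ell_t(v)>\sigma\}$ for all integers $0\le t<H$ and $W<\sigma\le2W$. The
next graph $J'$ is the disjoint union of the $HW$ graphs $J[S_{t,\sigma}]$. The next budget
is $\min\{2b,(\delta/2)\lg n\}$.

\emph{Rounds and memory.} By \cref{lem:potential}, $J'$ has at most
$HW(H+1)Ne^{-\eta^2W}\le2^{-2b}N$ vertices. So $2^bN=\tO(n)$ in every stage, and the graph
is empty after $O(\log\log n)$ stages. Each $J[S_{t,\sigma}]$ has density at most $k$, so
$J'$ has at most $kN\le2m$ edges. By \cref{lem:mpc}, a stage uses $\tO(m+n)$ global memory
and $O(H/h)=O(\eta^{-4}\log\log n)$ rounds.

\emph{Combining the stages.} A \emph{$\xi$-solution} is a choice of nonnegative shares in
which the shares of each edge sum to at least $1-\xi$ and all loads are at most
$(1+\xi)k$. We turn a $\xi$-solution of $J'$ into a $(\xi+O(\eta))$-solution of $J$.

Fix a pair $(t,\sigma)$. The edges inside $S_{t,\sigma}$ take their shares from the copy
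of $J[S_{t,\sigma}]$. Any other edge has its lower endpoint at time $t$ outside
$S_{t,\sigma}$. This endpoint gets share $1$ if it pays for the edge at step $t$, and all
other shares are $0$. Our solution is the average over all $HW$ pairs.

Fix $v$, write $\ell_t=\ell_t(v)$, and let $f_t=\min\{\ha_t(v),w\}-\mu$. We have
$\ell_{t+1}-\ell_t\ge f_t$, and both quantities are at most $w$ in absolute value. Hence
\[
f_t\cdot\mathbf1[\ell_t\le\sigma]\le
\min\{\ell_{t+1},\sigma\}-\min\{\ell_t,\sigma\}+w\cdot\mathbf1[|\ell_t-\sigma|\le w].
\]
For each $\sigma$, the differences telescope to at most $2W$. For each $t$, the last term
is nonzero for at most $3w$ values of $\sigma$. So the average of the left side over all
pairs is at most $2W/H+3w^2/W\le5\eta$. Let $\pi$ be the fraction of pairs with
$v\notin S_{t,\sigma}$. We have shown that
\begin{equation}\label{eq:avg}
\frac1{HW}\sum_{(t,\sigma):\ v\notin S_{t,\sigma}}\min\{\ha_t(v),w\}\le\mu\pi+5\eta\le2 .
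\end{equation}
By \eqref{eq:acc} and \eqref{eq:avg}, the pairs with $v\notin S_{t,\sigma}$ contribute at
most $(\pi+O(\eta))k$ to the load of $v$. The other pairs contribute at most
$(1-\pi)(1+\xi)k$. So the load is at most $(1+\xi+O(\eta))k$.

By \eqref{eq:avg} again, $v$ is both saturated and outside $S_{t,\sigma}$ for at most a
$2\eta$ fraction of the pairs. Together with \cref{lem:unpaid}, this shows that the shares
of each edge sum to at least $1-\xi-5\eta$.

The empty graph has a $0$-solution. Going back through the stages gives an
$O(\eta\log\log n)$-solution for the first graph. Scale the shares of each edge to sum to
$1$. For large $K$, the loads are at most $(1+\eps)k$.
\end{proof}

\begin{theorem}\label{thm:linear}
Whp, a $(1+\eps)$-approximate densest subgraph and an orientation of out-degree at most
$(2+\eps)\alpha$ can be computed in $O((\log\log n)^6)$ rounds, with $O(n^\delta)$ local
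memory and $\tO(m+n)$ global memory.
\end{theorem}
\begin{proof}
Assume $\eps<1$, and apply \cref{lem:linear} in parallel for all $k=(1+\eps)^j/4\le n$.
Every run with $(1+\eps)k<\rho^*$ returns a set of density greater than $k$. The densest
returned set is therefore a $(1+\eps)^2$-approximation.

Every run with $k\ge\rho^*$ returns a fractional orientation. So the best returned
fractional orientation has loads at most $(1+\eps)^2\rho^*$. Orient each edge out of an
endpoint with share at least $1/2$. The out-degrees are at most $2(1+\eps)^2\alpha$.
Rescaling $\eps$ completes the proof.
\end{proof}

\end{document}
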